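# Asynchronous Byzantine Agreement in Large Networks with Optimal Communication and Latency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give protocols for asynchronous binary Byzantine agreement among $n$ parties that take $O(1)$ expected time and $O(n^2)$ expected bits, with $O(n)$ bits per party. The adversary is strongly adaptive and computationally unbounded. The protocols assume private channels, but no setup, cryptography or erasure. For $t\le(1/4-\epsilon)n$ corruptions, the protocol is error-free and terminates almost surely. For $t\le(1/3-\epsilon)n$, it is always safe and terminates except with probability $2^{-n^{\Omega(1)}}$.

Both costs are optimal up to constant factors. The best previous setup-free protocols used $\tilde O(n^{2.5})$ bits, or $\tilde O(n^{7/3})$ hash-sized words, and had logarithmic latency. To obtain our result, we build a common coin from a constant-depth circuit of subquadratic size whose gates are evaluated by quorums. We also give an asynchronous counting procedure that stays accurate when some of these quorums are taken over.

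## 1 Introduction

In *Byzantine agreement*, parties holding input bits must decide on a common bit although some of them behave arbitrarily. In an asynchronous network this requires randomness [FLP85], and the cost of agreement is essentially the cost of tossing a *common coin*.

Canetti and Rabin [CR93] showed that private channels suffice for agreement in constant expected time, even against an adversary that chooses its victims during the execution. Their protocol sends a large polynomial number of bits. The known lower bound is $\Omega(n^2)$ [ACD+19, BKLL20]. Protocols that come close to it have all needed keys distributed in advance.

Mizrahi and Wattenhofer [MW26] recently obtained the first subcubic protocols without such keys, and posed two questions. Can the communication be reduced to $n^{2+o(1)}$? Can subcubic communication be combined with constant latency?

### 1.1 Our Contribution

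We answer both questions with one protocol, which meets the lower bound up to a constant factor.

We start from the method of Dani, King, Movahedi, Saia and Zamani [DKMSZ] for secure computation against a static adversary. They hand each gate of a circuit to a small *quorum*, so that each party does only its share of the work. They then use load-balanced *threshold counting* to detect when enough inputs have been committed.

An adaptive adversary can take over any quorum it likes, including the root of a counting tree. However, it can take over only $o(n)$ quorums in total. We therefore design a coin-tossing circuit with $O(n^{31/16})$ wires in which no set of $o(n)$ gates has much effect on a typical output.

### 1.2 Model

There are $n$ parties, connected pairwise by private, authenticated channels. The adversary is computationally unbounded. It sees the traffic pattern and schedules all messages.

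At any time it may corrupt a party, up to $t$ parties in total. It then learns that party's entire history, controls its actions, and may drop its undelivered messages. A party is *uncorrupted* at a given moment if it has not yet been corrupted, and *honest* if it is never corrupted.

Messages between honest parties are eventually delivered. *Latency* is measured from the moment the last honest party starts, in units of the longest delay of such a message. Communication is the number of bits sent by honest parties.

### 1.3 Problem Statement

**Byzantine Agreement.** Every party has an input bit. *Safety* requires that honest parties never decide differently, and that they decide only $b$ if all their inputs are $b$. *Termination* requires that all honest parties decide.

**Common Coin.** The parties have no inputs, and each outputs a bit. The coin is *$\rho$-good* if, for every adversary and each bit $b$, with probability at least $\rho$ no honest party outputs $1-b$.

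### 1.4 Our Results

Fix $\epsilon>0$. Hidden constants may depend on $\epsilon$.

**Theorem 1.** *There is an asynchronous Byzantine agreement protocol for $t\le(1/4-\epsilon)n$ with the following properties.*

- *It is always safe, and it terminates with probability 1.*
- *Each party sends $O(n)$ bits in expectation.*
- *The expected latency is $O(1)$.*

**Theorem 2.** *There is an asynchronous Byzantine agreement protocol for $t\le(1/3-\epsilon)n$ with the following properties.*

- *It is always safe, and it terminates outside a failure event of probability $2^{-n^{\Omega(1)}}$.*
- *Each party sends $O(n)$ bits in expectation.*
- *Conditioned on no failure, the expected latency is $O(1)$.*

For $t=\Theta(n)$, agreement in this model needs $\Omega(n^2)$ expected messages, even if a small constant error probability is allowed [ACD+19, BKLL20]. Both theorems are therefore optimal. They follow from our main construction.

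**Theorem 3.** *Let $\alpha\in\{1/4,1/3\}$ and $t\le(\alpha-\epsilon)n$. There is a $\rho$-good coin, for a constant $\rho>0$, in which each party always sends $O(n)$ bits. If all honest parties start it, they all output with latency $O(1)$. This last guarantee is unconditional for $\alpha=1/4$, and fails with probability $2^{-n^{\Omega(1)}}$ for $\alpha=1/3$.*

Local computation is polynomial. As in [MW26], the quorums are a fixed public part of the protocol, and we obtain them by the probabilistic method. The results are asymptotic, and our constants are far from practical.

**Paper Organization.** Section 2 reviews earlier work, and Section 3 states the tools we use. Section 4 gives the protocols and Section 5 proves the theorems. Two building blocks, approximate counting and quorum formation, are analyzed in Sections 6 and 7. Section 8 lists open problems.

## 2 Related Work

We concentrate on asynchronous protocols that tolerate $\Theta(n)$ strongly adaptive corruptions. Table 1 compares them.

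| Protocol | Resilience | Assumption beyond private channels | Bits | Latency |
|---|---|---|---|---|
| [CKS05] | $t<n/3$ | trusted dealer, cryptography | $O(\kappa n^2)$ | $O(1)$ |
| [FT25] | $t<n/3$ | public keys, reference string | $O(\kappa n^2)$ | $O(1)$ |
| [DDL+24] | $t<n/3$ | hashing | $O(\kappa n^3)$ | $O(1)$ |
| [MW26] | $(1/3-\epsilon)n$ | hashing | $\tilde O(\kappa n^{7/3})$ | $O(\log n)$ |
| [CR93] | $t<n/3$ | none | $\mathrm{poly}(n)$ | $O(1)$ |
| [AAPS24] | $t<n/4$ | none | $O(n^4\log n)$ | $O(1)$ |
| [MW26] | $(1/4-\epsilon)n$ | none | $\tilde O(n^{2.5})$ | $O(\log n)$ |
| Theorem 1 | $(1/4-\epsilon)n$ | none | $O(n^2)$ | $O(1)$ |
| Theorem 2 | $(1/3-\epsilon)n$ | none | $O(n^2)$ | $O(1)$ |

*Table 1. Expected costs, with security parameter $\kappa$. See also the comparison in [MW26].*

**Coins from Secret Sharing.** In the coins of Feldman and Micali [FM97] and of Canetti and Rabin [CR93], each party fixes a set of shared secrets before any is opened, and their sum becomes that party's random value. Our votes use the same device.

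With a plain public-key infrastructure, Abraham, Bacho and Stern [ABS26] obtain quadratic communication. Subquadratic protocols [BKLL20, FMT26] rely on setup, and subquadratic agreement also requires a weaker form of adaptivity.

**Quorums.** Bracha [Bra87b] used fixed committees against an adaptive adversary to run a majority coin in the style of Ben-Or [Ben83]. The closest work to ours is [MW26], which refines this approach for asynchronous networks. There, each committee tosses an almost perfect coin and publishes it to nearly everyone. Tossing these coins takes logarithmic time, and publishing them takes superquadratic communication. Our quorums do neither, and they never run an agreement protocol.

Quorums also give scalable agreement against static adversaries [KKKSS10] and in synchronous networks [KS11].

**Extraction and Counting.** Kamp and Zuckerman [KZ07] extract randomness from partly fixed bits by a walk on a cycle. We use such a walk because it is also insensitive to a few late changes. Approximate sums on a cycle appear in the coin of Freitas, Kuznetsov and Tonkikh [FKT22].

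Alistarh et al. [AAKS18] count votes in a tree to obtain a coin for crash faults. Reporting a quantity only when it changes by a constant factor is standard in distributed monitoring [CMY11].

## 3 Preliminaries

**Notation.** Let $\beta=\alpha-\epsilon$, $\delta=\epsilon/10$ and $\theta=1-\beta-2\delta$. Put

$$B=\lceil n^{1/16}\rceil,\quad K=B^{16},\quad d=B^9,\quad m=B^5,\quad M=dm=B^{14},$$

$$q=\lceil\log^2 n\rceil,\quad \tau=\lceil\alpha q\rceil-1,\quad f=\frac{2n}{\delta^2q}.$$

Thus $K=(1+o(1))n$, $f=o(n)$ and $q-\tau\ge2\tau+1$. We assume that $n$ is sufficiently large in terms of $\epsilon$. For bounded $n$, the coin of [CR93] with the sharing schemes below already suffices.

**Quorums.** A quorum consists of $q$ *seats*, each held by a party. A party with several seats plays them independently. At a given moment, a quorum is *good* if at most $\tau$ of its seats are corrupted, and *bad* otherwise. When no moment is specified, these words refer to the final set of corruptions.

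A party or seat *hears* a message from a quorum when it has received that message from $q-\tau$ of the quorum's seats.

**Reliable Broadcast** [Bra87a]. Any party can broadcast a value to a quorum using $\mathrm{poly}(q)$ messages, each containing the value. In a good quorum, all seats that accept a value while uncorrupted accept the same value. If the sender is honest, all honest seats accept its value within $O(1)$ time. If one honest seat accepts, all do within $O(1)$ time.

**Verifiable Secret Sharing.** An asynchronous verifiable secret sharing (AVSS) scheme lets one seat, the dealer, share a bit at a cost of $\mathrm{poly}(q,\kappa)$ bits. As long as the quorum is good, it has the following properties.

- **(V1)** Within $O(1)$ time after an honest dealer starts, or after any honest seat completes the sharing, all honest seats complete it. If they all then start reconstruction, they finish it within $O(1)$ time.
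- **(V2)** When an uncorrupted seat first completes the sharing, the execution so far determines a *committed bit*. It is the dealer's bit if the dealer is uncorrupted at that moment. Honest seats reconstruct only this bit.
- **(V3)** Consider any view of the adversary in which the dealer is uncorrupted and no uncorrupted seat has started reconstruction. This view has the same probability under both values of the dealer's bit. The view includes which seats have completed the sharing.

For $\tau<q/4$, there is such a scheme without error [BCG93]; see also [AAPS24]. For $\tau<q/3$, there is one in which (V1) and (V2) fail with probability at most $2^{-\kappa}$ [CR93].

Corruptions here are adaptive, as in [CR93]. For an errorless scheme this form follows from the static one: let a seat declare completion only after $q-\tau$ seats report it, and guess the corrupted seats in advance.

We take $\kappa=\lceil n^c\rceil$, with $c>0$ small enough that an instance costs $O(B)$ bits. Seats enforce this budget even in bad quorums. We use fewer than $n^2$ instances, and an attacker of one instance can simulate all the others. So the probability that any instance fails is at most $n^2 2^{-\kappa}$, and it is zero for $\alpha=1/4$.

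**Graded Binding Crusader Agreement** (GBCA) [ABY22]. For $t<n/3$ adaptive corruptions, there is a deterministic protocol with latency $O(1)$ and $O(n)$ bits per party, with the following guarantees. Each party inputs a bit and outputs either $\bot$ or a bit with grade 1 or 2.

- If all honest inputs are $b$, all honest outputs are $b$ with grade 2.
- If an honest party outputs $b$ with grade 2, every honest output is $b$ with some grade.
- When an uncorrupted party first outputs, there is a bit $b$ such that no honest party outputs $1-b$ in any continuation.

## 4 Our Protocols

The coin is the sign of a sum of *votes*. There are $K\approx n$ votes. Each has $d$ dealers, and each dealer stores one random bit in $m$ quorums. If the stored bits of a vote sum to $s$, the vote is roughly $\cos(s/d)$.

This choice serves two purposes. The secret bits move $s$ by about $m\sqrt d\gg d$, so the vote is almost unbiased whatever the corrupted dealers contribute. On the other hand, one stored bit moves the vote by at most $1/d$. So $f$ bad storage quorums move the total by at most $f/d\ll\sqrt K$.

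The parties cannot wait for all votes, and agreeing on which ones to count would itself need a coin. Instead, $n$ output gates each fix their own constant fraction of the votes before anything is opened. We will show that, with constant probability, nearly all of these sums have the same sign.

### 4.1 The Circuit

Let $I=[B]^{14}$, and identify $I$ with $[d]\times[m]$. Fix a function $\varphi$ from $\{0,\dots,M\}$ to the integers in $[-M,M]$ such that $|\varphi(s)-M\cos(s/d)|\le1$. Since $M/d=m$,

$$|\varphi(s)-\varphi(s')|\le 2m\,|s-s'|.\tag{1}$$

For every vote $j\in[K]$ and index $u\in I$ there are the following gates.

- The *leaf* $(j,0,u)$ has range $[0,1]$. If $u=(i,k)$, it stores the $k$-th copy of the bit of the $i$-th dealer of $j$.
- For $1\le\ell\le14$, the *counting gate* $(j,\ell,u)$ has range $[0,B^\ell]$. It adds the $B$ children $(j,\ell-1,u')$ for which $u'$ agrees with $u$ outside coordinate $\ell$.
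- The *wave gate* $(j,15,u)$ has range $[-M,M]$. It applies $\varphi$ to its only child $(j,14,u)$.

The counting gates form a butterfly network. Each gate $(j,14,u)$ is the root of a tree that contains every leaf of vote $j$ exactly once.

Above the votes there are two layers of *selection gates*.

- Split the votes into $K/B$ blocks of size $B$. For each block and each $u\in I$ there is a *group gate* with range $[-BM,BM]$. Its children are the gates $(j,15,u)$ with $j$ in the block.
- For each $o\in[n]$ there is an *output gate* with range $[-KM,KM]$. It has an index $u(o)$, and its children are the $K/B$ group gates with that index. We assign indices so that each serves at most $B^2$ output gates.

Write $R(g)$ for the length of the range of $g$. The *inputs* of a counting or wave gate are all its children. The inputs of a selection gate are a subset of its children, chosen during the protocol.

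### 4.2 Assigning the Parties

Each vote and each selection gate has an *owner*. Party $o$ owns output gate $o$. Votes are given to the parties in round-robin order. The other roles come from four families of lists with entries in $[n]$:

1. for each gate, its quorum, a list of length $q$;
2. for each vote, its $d$ dealers;
3. for each index $u$, the $K/B$ owners of the group gates with that index;
4. for each party $p$, a list $\Gamma(p)$ of $q$ output gates to which $p$ listens.

Entries are counted with multiplicity. A list is *typical for* $X\subseteq[n]$ if the fraction of its entries in $X$ is within $\delta$ of $|X|/n$. Section 7 proves the following.

**Theorem 4.** *The lists can be chosen with these properties.*

- *(a) For every $X\subseteq[n]$ and each family, at most $2n/(\delta^2s)$ lists are atypical for $X$, where $s$ is the length of the lists in that family.*
- *(b) In each family, and among the quorums of each kind of gate, every element of $[n]$ occurs at most twice the average number of times.*

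Finally, we reassign the first seat of each leaf to its dealer. Since $(\beta+\delta)q+1\le\tau$, part (a) shows that **at most $f$ gates are bad in any execution**.

### 4.3 The Coin

A seat *announces* a message by sending it to all seats of all parents of its gate. For an output gate $o$, the recipients are instead the parties $p$ with $o\in\Gamma(p)$.

All rules run concurrently and stay active after a party outputs. Malformed messages, including out-of-range counts and estimates, are ignored. Each seat announces Ready at most once, and further Ready messages from it are ignored. Ties are broken in any fixed way.

**Protocol 1: Coin** (for party $p$)

1. **Input Commitment.** Whenever $p$ is the $i$-th dealer of a vote $j$, it picks a uniform bit $x_{j,i}$. It shares this bit by an independent AVSS instance in each of the $m$ corresponding leaves.
2. **Selection.** Run Wait-For-Votes in all roles. On hearing Ready from at least $\theta q$ entries of $\Gamma(p)$, send Go to all parties.
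3. **Circuit Evaluation.** On receiving Go from at least $n/2$ parties, *release*: start Approx-Count in all seats.
4. **Output Propagation.**
   - (a) When a seat of an output gate first holds a pair $(z,w)$ with $w\le M\sqrt K$, it announces the bit 1 if $z>0$, and 0 otherwise.
   - (b) Party $p$'s *bit for* an output gate is the majority of the first $q-\tau$ bits received from distinct seats of that gate. When $p$ has bits for at least $\theta q$ entries of $\Gamma(p)$, it sends their majority to all parties in a Final message.
   - (c) Once $p$ has released and has Final messages from at least $\theta n$ parties, it outputs their majority.

**Protocol 2: Wait-For-Votes**

1. **Leaves.** A seat that completes the sharing sends Complete to the vote's owner. When the owner has heard Complete from at least $2M/3$ leaves, it reliably broadcasts 1 to those leaves and 0 to the other leaves of the vote. A seat announces Ready(0) on accepting 0. It announces Ready(1) once it has accepted 1 and completed the sharing.
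2. **Counting gates.** On hearing a Ready count from every child, a seat announces Ready with the sum of these counts.
3. **Wave gates.** On hearing a count of at least $2M/3$ from the child, a seat announces Ready.
4. **Selection gates.**
   - (a) A seat sends Echo($c$) to the gate's seats and owner when it hears Ready from child $c$, or when it receives Echo($c$) from $\tau+1$ seats of the gate. It does this once per child.
   - (b) When the owner has heard Echo($c$) from the gate for at least one fifth of the children $c$, it reliably broadcasts this set of children to the gate.
   - (c) A seat that accepts a set containing at least one fifth of the children takes it as the gate's inputs. It announces Ready once it has heard Echo($c$) from the gate for every input $c$.

In the next protocol, each seat maintains an integer *estimate* $z$ and a nonnegative integer *radius* $w$.

**Protocol 3: Approx-Count**

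1. A leaf seat that has accepted 0 holds the pair $(0,0)$. A leaf seat that has accepted 1 and completed the sharing reconstructs a bit $x$, and then holds $(x,0)$.
2. Any other seat proceeds as follows once it knows its gate's inputs.
   - (a) For each input $c$ and each seat of $c$, store a pair, initially $(0,R(c))$. Replace it whenever that seat announces a pair with smaller radius.
   - (b) Take the $q-\tau$ stored pairs for $c$ with the smallest radii. Let $z_c$ be the lower median of their estimates, and let $w_c$ be the largest of their radii.
   - (c) At a wave gate, hold $(\varphi(z_c),\,2m\,w_c)$. At other gates, hold $(\sum_c z_c,\sum_c w_c)$, summing over the inputs.
3. A seat of a non-output gate announces its first pair. It announces its current pair again whenever the last announced radius is positive and the current radius is at most half of it.

### 4.4 Agreement

We use the standard loop from [ABY22]. Messages for an instance that a party has not started are buffered.

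**Protocol 4: Agreement.** Each party starts with its input as its current bit. In each iteration it does the following.

1. Run GBCA on the current bit. If the result has grade 2, decide that bit.
2. Run a fresh instance of Coin.
3. Take the GBCA bit as the current bit, or the coin's output if GBCA returned $\bot$.

A party that first decides in iteration $r$ starts no iteration after $r+1$. It keeps serving the instances it has started.

## 5 Proof of Theorems 1–3

### 5.1 Proof Sketch and Definitions

We stop the execution just before any secret is opened, and assign every gate an ideal value determined at that moment. Secrecy gives us the distribution of these values. A deterministic argument then shows that later corruptions and delays can move most outputs only slightly away from them.

The *freeze* is the first moment at which an uncorrupted party releases, taken just before it starts Approx-Count. If there is no freeze, no honest party outputs.

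A gate is *early* if, at the freeze, it is good and one of its uncorrupted seats has announced Ready. By reliable broadcast, an early leaf has a unique accepted bit, and an early selection gate has a unique input set.

**Frozen values.** A leaf is *included* if it is early and its accepted bit is 1. Define $y(g)$ as follows.

- For an included leaf, $y$ is its committed bit. For any other leaf, $y=0$.
- For a counting gate, $y$ is the sum over its children. Thus $y(j,14,u)$ equals a number $s_j$ that does not depend on $u$.
- For a wave gate, $y(j,15,u)=\varphi(s_j)$.
- For an early selection gate, $y$ is the sum over its inputs. For any other selection gate, $y=0$.

For an early output gate $o$, let $J_o$ be the set of votes selected by the early group gates among its inputs. Then

$$y(o)=\sum_{j\in J_o}\varphi(s_j).\tag{2}$$

**Damage.** Put $\lambda_g=2m$ for wave gates and $\lambda_g=1$ for all other gates. Using the final set of bad gates, define

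$$\Delta(g)=R(g)\cdot\mathbf 1[g\text{ is bad}]+\lambda_g\sum_{c\text{ a child of }g}\Delta(c).$$

An output gate $o$ is *intact* if $\Delta(o)\le B^{21}$. An intact gate is good. It has at most $B^6$ bad children, since each contributes at least $2B^{15}$. Note that $M\sqrt K=B^{22}$.

Section 6 proves the following.

**Theorem 5.** *In every execution without an AVSS failure:*

- *(a) All but $3f$ output gates are intact.*
- *(b) If $o$ is early and intact, every pair $(z,w)$ held by an honest seat of $o$ satisfies $|z-y(o)|\le w+B^{21}$.*
- *(c) Let $o$ be intact. Suppose that by time $T$ all honest parties have released and an honest seat of $o$ has announced Ready. Then by time $T+O(1)$ all honest seats of $o$ have radius at most $M\sqrt K$.*

We will also use the fact that readiness passes down the circuit.

**Lemma 1.** *Each input of an early gate is early or bad. Moreover, if an honest seat of a good gate has announced Ready, then each input of that gate is bad or has an honest seat that has already announced Ready.*

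*Proof.* Let $Y$ be the set of parties corrupted at the freeze for the first claim, and the final set of corrupted parties for the second. The gate has at most $\tau$ seats in $Y$, and a seat outside $Y$ has announced Ready. Let $c$ be an input.

Some seat of the gate outside $Y$ has heard Ready from $c$. For counting and wave gates this is immediate. For a selection gate, consider the first seat outside $Y$ to send Echo($c$). It cannot have received $\tau+1$ echoes, so it heard Ready from $c$.

If $c$ is good, one of the $q-\tau$ senders of that message lies outside $Y$, as required. ∎

### 5.2 Termination

**Lemma 2.** *If all honest parties start Coin and no AVSS instance fails, they all output within $O(1)$ time.*

*Proof.* Let $X$ be the final set of corrupted parties.

*Votes.* Call a vote *clean* if its owner is honest, its dealer list is typical for $X$, and all its gates are good. The number of other votes is at most

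$$t+(K-n)+O(n/d)+f\le K/3.$$

In a clean vote, more than $2M/3$ leaves have honest dealers. By (V1), the owner broadcasts within $O(1)$ time, and all honest seats of the leaves it marks with 1 complete the sharing. The correct counts then move up the butterfly. So all honest seats of all its wave gates announce Ready within $O(1)$ time.

*Selection gates.* Consider a good selection gate with an honest owner. Suppose that one fifth of its children are good and have had Ready announced by all their honest seats. The gate's honest seats echo these children, so the owner broadcasts some set.

Each member of that set has been echoed by at least $q-2\tau\ge\tau+1$ honest seats, so all honest seats echo it. Hence all honest seats of the gate announce Ready within $O(1)$ further time.

*Output gates.* Let $U$ be the set of intact output gates $o$ with honest owners for which the list of group owners at index $u(o)$ is typical for $X$. Only $O(B)$ of these lists are atypical, and each serves at most $B^2$ outputs. Therefore

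$$|U|\ge n-t-3f-O(B^3)\ge(1-\beta-\delta)n.$$

At most a $5/12$ fraction of the blocks contain fewer than $B/5$ clean votes. For $o\in U$, consider the children of $o$ that are good, have an honest owner, and have at least $B/5$ clean votes. They form a fraction at least $1-5/12-1/3-o(1)>1/5$ of its children. Applying the observation about selection gates twice, all honest seats of $o$ announce Ready within $O(1)$ time.

*Parties.* At least $n-t-f\ge\theta n$ honest parties have lists typical for $U$, and hence at least $\theta q$ entries in $U$. They send Go, so all honest parties release. By Theorem 5(c), all honest seats of gates in $U$ then announce bits. The same honest parties send Final, and every honest party outputs. Each of these steps takes $O(1)$ time. ∎

### 5.3 Security of Input Commitment

We may assume that the adversary is deterministic. Call $x_{j,i}$ *hidden* if, at the freeze, its dealer is uncorrupted and all $m$ of its leaves are good.

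The *record* consists of the following data up to the freeze:

- the adversary's view;
- the schedule, the sharing completions, and all messages outside AVSS instances;
- the bits that are not hidden, with the complete executions of their AVSS instances.

The record determines which bits are hidden, which gates are early, which leaves are included, and the sets $J_o$. It also determines the committed bit of every included leaf whose dealer's bit is not hidden.

**Lemma 3.** *Conditioned on any record, the hidden bits are independent and uniform.*

*Proof.* Draw all dealer bits and all AVSS random tapes in advance, and fix a record. Before the freeze, the actions of uncorrupted parties outside AVSS are determined by the schedule, the completions and the adversary's messages.

The execution therefore produces the given record exactly when two conditions hold. First, the non-hidden bits have their recorded values. Second, each AVSS instance, run with the recorded adversarial actions and schedule, produces its part of the record. This equivalence follows by induction on the steps of the execution.

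Given the dealer bits, the conditions on different instances involve disjoint random tapes, so their probabilities multiply. An instance of a non-hidden bit does not involve any hidden bit. For an instance of a hidden bit, apply (V3) to the adversary that replays the recorded actions. It shows that this factor is the same for both values of the bit.

The probability of the record is thus the same for every assignment to the hidden bits. Bayes' rule gives the claim. ∎

Call a vote *sound* if at least $M/10$ of its leaves are included and store hidden bits. The record determines which votes are sound. Put $v_j=\varphi(s_j)/M\in[-1,1]$.

**Lemma 4.** *Conditioned on any record, the $v_j$ are independent. If $j$ is sound, then $|\mathbf E v_j|\le2/M$ and $\operatorname{Var}v_j\ge1/3$.*

*Proof.* By (V2), $s_j$ is a constant plus $\sum_i a_ix_{j,i}$. Here $i$ ranges over the hidden bits of vote $j$, and $a_i\le m$ is the number of included copies of bit $i$. Different votes use different bits, so Lemma 3 gives independence.

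If $j$ is sound, then $\sum a_i\ge dm/10$, and so $\sum a_i^2\ge dm^2/100$ by Cauchy–Schwarz. Recall that $0\le\cos x\le e^{-x^2/2}$ for $|x|\le\pi/2$. For $h\in\{1,2\}$, the characteristic function of $s_j$ gives

$$\bigl|\mathbf E\cos(hs_j/d)\bigr|\le\prod_i\cos\frac{ha_i}{2d}\le\exp\Bigl(-\frac{\sum_i a_i^2}{8d^2}\Bigr)\le\exp\Bigl(-\frac{m^2}{800d}\Bigr)=e^{-B/800}.$$

We have $|v_j-\cos(s_j/d)|\le1/M$, so the case $h=1$ bounds the mean. The case $h=2$ and the identity $\cos^2x=(1+\cos2x)/2$ give $\mathbf Ev_j^2\ge1/2-o(1)$, which bounds the variance. ∎

### 5.4 Security of Selection

Let $\mathcal O$ be the set of early output gates $o$ such that $J_o$ contains at least $K/30$ sound votes and at most $\sqrt K$ other votes. The record determines $\mathcal O$. It does not determine intactness, which depends on later corruptions.

**Lemma 5.** *Every early and intact output gate belongs to $\mathcal O$.*

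*Proof.* For a leaf or counting gate $g$, let $N(g)$ be the number of included leaves in its tree. We first claim that any count heard from $g$ before the freeze is at most $N(g)+\Delta(g)$.

If $g$ is bad, the count is at most $R(g)\le\Delta(g)$. If $g$ is good, an honest seat announced the count. At a leaf, a count of 1 then means that the leaf is included. At a counting gate, the count is a sum of counts heard from the children, and the claim follows by induction.

Now let $o$ be early and intact, and put $u=u(o)$. By Lemma 1, all but $B^6$ of its inputs are early. Hence

$$|J_o|\ge(B^{15}/5-B^6)\cdot B/5\ge K/26.$$

Consider a vote $j\in J_o$ that satisfies three conditions:

1. $\Delta(j,15,u)<M$;
2. its dealer list is typical for the final set of corrupted parties;
3. fewer than $d/10$ of its leaves are bad.

By condition 1, its wave gate is good, and $\Delta(j,14,u)<M/(2m)\le M/10$. By Lemma 1, the wave gate is early. So a count of at least $2M/3$ was heard from $(j,14,u)$ before the freeze. By the claim, at least $2M/3-M/10$ leaves of $j$ are included.

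By conditions 2 and 3, at most $d/3+d/10$ bits of $j$ are not hidden. The number of included leaves with hidden bits is therefore at least

$$\Bigl(\frac23-\frac1{10}-\frac13-\frac1{10}\Bigr)M>\frac M{10}.$$

Thus $j$ is sound.

Since $\sum_j\Delta(j,15,u)\le\Delta(o)\le B^{21}$, at most $B^7$ votes violate condition 1. At most $O(n/d)$ violate condition 2, and at most $10f/d$ violate condition 3. The total is $O(B^7)\le B^8=\sqrt K$. Finally, $K/26-\sqrt K\ge K/30$. ∎

**Lemma 6.** *If the freeze occurs, at least $(\theta-\delta)n-f$ output gates are early.*

*Proof.* Let $E$ be the set of output gates that are early or bad. At the freeze, at least $n/2-t>f$ uncorrupted parties have sent Go. Each of them has at least $\theta q$ entries of its list in $E$. By Theorem 4(a), one of these lists is typical for $E$. Hence $|E|\ge(\theta-\delta)n$, and at most $f$ members of $E$ are bad. ∎

### 5.5 Security of the Output Stage

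The adversary chooses the sets $J_o$, and two of them may be disjoint. Nevertheless, a small tilt of all the sound votes pushes nearly all of the sums in the same direction.

**Lemma 7.** *There is a constant $\rho>0$ with the following property. Condition on any record and fix $\sigma\in\{-1,1\}$. With probability at least $2\rho$, all but $\delta n$ gates $o\in\mathcal O$ satisfy $\sigma y(o)\ge2M\sqrt K$.*

*Proof.* Let $\mathbf P$ be the conditional distribution. For each sound vote put $\xi_j=\sigma(v_j-\mathbf Ev_j)$. By Lemma 4, these variables are independent and centered, with $1/3\le\mathbf E\xi_j^2\le1$. Each takes values in an interval of length 2.

For $o\in\mathcal O$, let $Z_o$ be the sum of $\xi_j$ over the sound votes in $J_o$. By (2) and Lemma 4,

$$\sigma y(o)/M\ge Z_o-2K/M-\sqrt K\ge Z_o-2\sqrt K.$$

So it suffices to bound from below the probability of the event $G$ that all but $\delta n$ gates in $\mathcal O$ have $Z_o\ge4\sqrt K$.

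Set $a=\sqrt{2\ln(2/\delta)}$ and $A=90(4+a)$. Define

$$L=\prod_{j\text{ sound}}\Bigl(1+\frac{A\xi_j}{\sqrt K}\Bigr).$$

For large $n$, each factor is positive and has mean 1. Thus $L$ is the density of a distribution $\mathbf Q$ under which the $\xi_j$ are still independent. Under $\mathbf Q$, each has mean at least $A/(3\sqrt K)$.

Consequently $\mathbf E_{\mathbf Q}Z_o\ge A\sqrt K/90=(4+a)\sqrt K$. Hoeffding's inequality gives

$$\mathbf Q\bigl[Z_o<4\sqrt K\bigr]\le e^{-a^2/2}=\delta/2.$$

By Markov's inequality, $\mathbf Q[G]\ge1/2$. Also $\mathbf E_{\mathbf P}L^2\le(1+A^2/K)^K\le e^{A^2}$. Cauchy–Schwarz now gives

$$\frac14\le\mathbf Q[G]^2=\bigl(\mathbf E_{\mathbf P}[L\mathbf 1_G]\bigr)^2\le e^{A^2}\,\mathbf P[G].$$

Take $\rho=e^{-A^2}/8$. ∎

**Lemma 8.** *Coin is $\rho$-good.*

*Proof.* Fix a bit $b$ and put $\sigma=2b-1$. If there is no freeze, no honest party outputs. Suppose then that the freeze occurs, that the event of Lemma 7 holds, and that no AVSS instance fails.

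Let $W$ be the set of early and intact output gates with $\sigma y(o)\ge2M\sqrt K$. By Theorem 5(a) and Lemmas 5 and 6,

$$|W|\ge(\theta-2\delta)n-4f\ge(1-\beta-5\delta)n.$$

When an honest seat of $o\in W$ announces its bit, Theorem 5(b) gives $|z-y(o)|\le M\sqrt K+B^{21}<2M\sqrt K$. So it announces $b$. Since $q-\tau>2\tau$, any honest party's bit for $o$ is $b$.

Theorem 4(a) holds for all sets, so it applies to $W$. All but $f$ parties have at most $(\beta+6\delta)q$ entries outside $W$. This is less than $\theta q/2$, because $3\beta+14\delta<1$.

At most $t+f<\theta n/2$ parties therefore send a Final message containing $1-b$, and no honest party outputs $1-b$. The cases we have considered have total probability at least $2\rho-n^22^{-\kappa}\ge\rho$. ∎

### 5.6 Cost Analysis

**Lemma 9.** *Each party sends $O(n)$ bits in Coin.*

*Proof.* All counts, estimates, radii and gate names have $O(\log n)$ bits. Radii halve between announcements, so a seat announces $O(\log n)$ pairs. Theorem 4(b) gives the following bounds.

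| Role | Number per party | Bits per role |
|---|---|---|
| Dealer, including its $m$ leaf seats | $O(B^9)$ | $\tilde O(B^6)$ |
| Seat of a leaf, counting or wave gate | $\tilde O(B^{14})$ | $\tilde O(B)$ |
| Seat or owner of a group gate | $\tilde O(B^{13})$ | $\tilde O(B^2)$ |
| Seat or owner of an output gate | $\tilde O(1)$ | $\tilde O(B^{15})$ |
| Owner of a vote | at most 2 | $\tilde O(B^{14})$ |

The total is $\tilde O(B^{15})=\tilde O(n^{15/16})$. The only other messages are Go and Final. Each has constant length and is sent once to every party. ∎

Lemmas 2, 8 and 9 prove Theorem 3.

### 5.7 From the Coin to Agreement

*Proof of Theorems 1 and 2.* If all honest parties enter an iteration with the bit $b$, they obtain $b$ with grade 2 and keep it. Now let $r$ be the first iteration in which an honest party obtains grade 2, say for $b$. Every honest party that finishes iteration $r$ then holds $b$. These two facts give safety, whatever the coins do.

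No honest party declines to start an iteration up to $r+1$. So, absent an AVSS failure, each of these iterations takes $O(1)$ time, and all honest parties decide by iteration $r+1$.

In any iteration, condition on the execution up to the first GBCA output by an uncorrupted party. A bit $b$ is bound at that moment, and no uncorrupted party has started this iteration's coin. With probability at least $\rho$, no honest party gets $1-b$ from the coin. In that case, all honest parties that finish the iteration hold $b$, and at most two more iterations are started.

The number of iterations started is therefore stochastically dominated by a geometric variable of mean $1/\rho$, plus 2. Iteration $i$ costs each party $O(n\log(i+1))$ bits, including iteration numbers. Summing against the geometric tail gives $O(n)$ expected bits per party.

The same tail shows that an AVSS failure ever occurs with probability $O(n^22^{-\kappa})$, or zero when $\alpha=1/4$. Conditioned on no failure, the expected latency is $O(1)$. ∎

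## 6 Asynchronous Approximate Counting

This section proves Theorem 5. The counting tree of [DKMSZ] cannot be used directly, because a single bad quorum at its root would control the count. In the butterfly, a gate with a larger range serves proportionally fewer outputs.

**Proof of (a).** Expand the definition of $\Delta$, and consider what one bad non-output gate contributes to $\sum_o\Delta(o)$.

A gate at level $\ell\le14$ lies below $B^{14-\ell}$ wave gates, by one path each. Each wave gate lies below at most $B^2$ output gates, again by one path each. So the contribution is at most

$$B^\ell\cdot B^{14-\ell}\cdot2m\cdot B^2=2B^{21}.$$

A bad wave gate contributes at most $2B^{16}$, and a bad group gate at most $2B^{17}$.

The sum of $\Delta(o)$ over good output gates is thus at most $2fB^{21}$. At most $2f$ of them fail to be intact, and at most $f$ output gates are bad. ∎

**Proof of (b).** We show by induction on height that, if $g$ is good and early, every pair held by an honest seat of $g$ satisfies

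$$|z-y(g)|\le w+\Delta(g).\tag{3}$$

At a leaf, reliable broadcast and (V2) give $z=y(g)$.

At any other gate, all honest seats that hold a pair use the input set that defines $y(g)$. We claim that each input $c$ satisfies

$$|z_c-y(c)|\le w_c+\Delta(c).\tag{4}$$

If $c$ is bad, then $z_c$ and $y(c)$ both lie in its range, and $R(c)\le\Delta(c)$.

Otherwise $c$ is early by Lemma 1. Every pair stored for an honest seat of $c$ satisfies (3) for $c$. This holds by induction for announced pairs, and trivially for the initial pair $(0,R(c))$.

Among the $q-\tau\ge2\tau+1$ pairs used, at most $\tau$ belong to corrupted seats. The median $z_c$ therefore lies between two estimates stored for honest seats, both with radius at most $w_c$. This proves (4).

Summing (4) over the inputs, or applying (1) at a wave gate, proves (3). For an intact output gate, $\Delta(o)\le B^{21}$. ∎

**Proof of (c).** Let $g$ be a good gate of height $h$ at which an honest seat has announced Ready by time $T$. We show that from time $T+O(h+1)$ on, every honest seat of $g$ holds a radius of at most $2^h\Delta(g)$. If $g$ is not an output gate, the seat has also announced such a radius.

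At a leaf, all honest seats accept the same bit within $O(1)$ time. If that bit is 1, an honest seat has completed the sharing. Since all honest parties have released, (V1) shows that all honest seats complete the sharing and reconstruct within $O(1)$ time. In both cases they announce radius 0.

At a higher gate, all honest seats know the inputs by time $T+O(1)$. A bad input $c$ always has $w_c\le R(c)\le\Delta(c)$. A good input satisfies the induction hypothesis by Lemma 1. It has at least $q-\tau$ honest seats, so $w_c\le2^{h-1}\Delta(c)$ once their announcements arrive.

The radius held at $g$ is then at most $2^{h-1}\Delta(g)$, and it never increases. By the announcement rule, the last announced radius is at most twice the current one. This completes the induction.

Output gates have height 17. For an intact one, the radius falls to at most $2^{17}B^{21}\le B^{22}=M\sqrt K$. ∎

## 7 Quorum Formation

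We prove Theorem 4 by the usual probabilistic argument for committees and samplers [Bra87b, Zuc97].

*Proof.* Choose all list entries independently and uniformly from $[n]$. Each family has at most $n^2$ lists, of a common length $s\ge q$.

For a fixed set $X$, Hoeffding's inequality shows that a list is atypical with probability at most $2e^{-2\delta^2s}$. Let $h$ be the least integer exceeding $2n/(\delta^2s)$. For large $n$ we have $2n^2\le e^{\delta^2s}$. So the probability that some $X$ has $h$ atypical lists in the family is at most

$$2^n\bigl(2n^2e^{-2\delta^2s}\bigr)^h\le2^ne^{-\delta^2sh}\le2^ne^{-2n}.$$

Part (b) concerns $O(n)$ binomial counts, each with mean at least $q$. By a Chernoff bound, each exceeds twice its mean with probability at most $e^{-q/3}$.

A union bound shows that the random lists satisfy (a) and (b) with probability $1-o(1)$. ∎

Because (a) holds for every set $X$, the adversary may know the lists in advance, and the same lists serve in every execution.

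## 8 Conclusion

With private channels and no setup, asynchronous Byzantine agreement against $(1/3-\epsilon)n$ strongly adaptive corruptions has expected bit complexity $\Theta(n^2)$. This bound is attained with constant expected latency and balanced load.

Several questions remain. Can the same costs be achieved for $n=3t+1$, where small quorums need not inherit the corruption bound? Can they be achieved with almost-sure termination when $t$ lies between $n/4$ and $n/3$? Is there a leader election protocol with the same costs, and is there a version of the coin with practical constants?
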